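\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\G{{\Gamma}}
\def\bb{{bb}}
\def\bs{\backslash}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{{\varepsilon}}
\def\ee{{\mathbf e}}
\def\II{{\mathrm{II}}}
\def\Ccal{{\mathcal C}}
\def\Jcal{{\mathcal J}}
\def\Ncal{{\mathcal N}}
\def\Ocal{{\mathcal O}}
\newcommand\proj{\operatorname{Proj}}
\newcommand\rk{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{The setting}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title[Compactifications defined by the discriminant]{Compactifications defined by the discriminant: the first flip of the moduli space of $K3$ surfaces}
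\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda$ be the Hodge class and $\Delta$ the discriminant on the moduli space of polarized $K3$ surfaces of genus $g$. We show that the log canonical models attached to $\Delta$ exist in every genus and that the first of them is a semitoric compactification. On that compactification $504\lambda-\Delta$ is nef for every $g$. For $g\ge 146$ we determine the nef threshold exactly and prove that the first birational modification is a flip along the loci of the triangle singularity $x^2+y^3+z^7$. The threshold equals $504$ for all large $g$. This is the analogue for $K3$ surfaces of the theorem of Cornalba and Harris and of the first step of the Hassett--Keel program.
\end{abstract}

\maketitle

\section*{Introduction}

The moduli space $X$ of polarized $K3$ surfaces of genus $g$ is an arithmetic quotient of a type IV domain. Two divisor classes are present on it in every genus: the automorphic line bundle $\lambda$, and the discriminant $\Delta$, which parametrizes the surfaces with a rational double point. The discriminant comes from an arithmetic arrangement. Looijenga \cite[\S 3.3]{L} proved that for $g>2$ it is not $\QQ$-Cartier on the Baily--Borel compactification $X^\bb$, so that no automorphic form defines it. One is then led to consider all automorphic forms that vanish on $\Delta$, ordered by the ratio of their weight to their order of vanishing, and the compactifications that these forms define.

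For curves the corresponding question has a well-known answer. By Cornalba and Harris \cite{CH}, $a\lambda-\delta$ is ample on $\overline{\mathcal M}_g$ exactly when $a>11$, and at $a=11$ elliptic tails get replaced by cusps \cite{HH}. This is where the Hassett--Keel program begins. Laza and O'Grady \cite{LO} proposed such a program for $K3$ surfaces as a refinement of Looijenga's comparison of $X^\bb$ with GIT quotients. They predicted that for quartics it starts with a flip related to the triangle singularity $E_{12}$. The quartic case was settled by Ascher, DeVleming and Liu \cite{ADL} by means of K-stability. Both GIT and K-stability rely here on a Fano variety that contains the surfaces, and that restricts them to small genus.

Our aim is to take the first step of this program without such a restriction. We begin by showing that the algebra of $a\lambda-\Delta$ is finitely generated for every $g$ and every rational $a>38$; this is the range in which $a\lambda-\Delta$ is proportional to a log canonical divisor. For $a$ large its proj is a fixed small modification $Y$ of $X^\bb$, which turns out to be semitoric in the sense of \cite{L}. The main result, Theorem \ref{thm:main}, says how far one can go on $Y$. Let $\nu_g$ be the least number of pairs of roots of a lattice in the genus of $E_8\oplus\la 2g-2\ra$. We prove:
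\begin{enumerate}
\item[---] \emph{For every $g\ge 2$, the class $a\lambda-\Delta$ is ample on $Y$ when $a>504$.}
\item[---] \emph{If $\nu_g\le 10$, which is so for all $g\ge 146$, then $a\lambda-\Delta$ is ample on $Y$ if and only if $a>504-2\nu_g$. For $g\ge 17500$ we have $\nu_g=0$.}
\item[---] \emph{When $\nu_g\le 10$, the modification at $a=504-2\nu_g$ is a flip. Its center is an explicit union of ten-dimensional loci of $K3$ surfaces whose Picard lattice contains the $T_{2,3,7}$ lattice.}
\end{enumerate}
Each of these loci is normalized by the weighted projective space of the negative weight deformations of $x^2+y^3+z^7$, and $504$ is the degree of the discriminant of that singularity. So this singularity plays for $K3$ surfaces the part that the cusp plays for curves. We do not determine the threshold when $\nu_g>10$, nor the later walls.

Finite generation is a rather direct consequence of work of Birkar \cite{Bi} and Hashizume--Hu \cite{HaHu}; that the minimal model program should give such results was foreseen in \cite{LO}. The real work lies in the bound. The use of Borcherds' form of weight $12$ to control the discriminant goes back to \cite{BKPS}. It gives what we need for families of Picard number at most $10$, but not beyond. For larger Picard number we exploit the fact that the family lies in a fibre of a contraction, as Kawamata did for extremal rays \cite{Ka}. We apply adjunction in a tower of locally symmetric subvarieties, where it becomes a local problem on root systems. The boundary is handled with theta functions, in the spirit of \cite{Hu}.

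The paper is arranged as follows. Section \ref{sec:models} constructs the models. Section \ref{sec:boundary} describes $Y$ over the boundary components and bounds the discriminant on curves that lie there. Section \ref{sec:forms} collects the automorphic forms and lattices that we use, and Section \ref{sec:adj} contains the adjunction argument. The main theorem is proved in Section \ref{sec:flip}. In Section \ref{sec:git} we deduce that in degrees $6$ and $8$ the models interpolate between $X^\bb$ and the GIT quotient of complete intersections.

\section*{List of Notation}
\begin{itemize}
\item[$\DD_T$] The type IV domain of a lattice $T$ of signature $(2,n)$.
\item[$H$] The $\QQ$-divisor $\frac12\Delta$.
\item[$\II$] The even unimodular lattice $\II_{2,26}$.
\item[$\ell_v$] The linear form $(v,\cdot)$, a section of $\lambda^{-1}$ on the domain.
\item[$R(M)$] The set of roots, that is, of $(-2)$-vectors, of a lattice $M$. The zero set of $\ell_\delta$ is the \emph{mirror} of the root $\delta$. We name negative definite lattices by their positive definite counterparts, and the norm of a vector in such a lattice is minus its square.
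\item[$\nu(M)$] The number of pairs $\pm\delta$ in $R(M)$, for $M$ definite.
\item[$W(R)$] The Weyl group of $R$.
\item[$X'$] The quotient of the domain by a neat normal congruence subgroup $\G'\subset\G$, which we shrink when needed.
\end{itemize}

\section{The log canonical models}\label{sec:models}

Fix $g\ge 2$ and put $\Lambda=U^2\oplus E_8^2\oplus\la 2-2g\ra$ and $\DD=\DD_\Lambda$. Let $\G$ be the group of isometries of $\Lambda$ that preserve $\DD$ and act trivially on the discriminant group, so that $X=\G\bs\DD$. The reflections in the roots belong to $\G$. Hence the reduced sum of the mirrors is the pull-back of $H=\frac12\Delta$. The rest of the branching of $\DD\to X$ defines a boundary $\QQ$-divisor $B$ with
\begin{equation}\label{eq:can}
K_X+B+H=19\lambda .
\end{equation}
The pair $(X^\bb,B+H)$ is log canonical, and it is klt on $X$ (\cite{Mu}, \cite{Al}).

For a positive rational number $\mu$ let $A_\mu$ be the section algebra of $\mu\lambda-H$ on $X^\bb$. For $m$ sufficiently divisible, its degree $m$ part consists of the automorphic forms of weight $\mu m$ that vanish to order $m$ on every mirror. By \eqref{eq:can}, $\mu\lambda-H$ is proportional to $K_X+B+(1-19/\mu)H$.

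\begin{proposition}\label{prop:Y}
There is a small projective modification $Y\to X^\bb$, an isomorphism over $X$, on which $-H$ is $\QQ$-Cartier and relatively ample.
\end{proposition}
\begin{proof}
Take a $\QQ$-factorial dlt modification $\pi:V\to X^\bb$ of the pair $(X^\bb,B+H)$. Write its boundary as $B_V+H_V$, with $H_V$ the strict transform of $H$. Since $K_V+B_V+H_V$ is relatively trivial, $(V,B_V)$ has a good minimal model over $X^\bb$ by \cite[Theorem 1.1]{Bi}. So the sheaf of algebras $\oplus_m\pi_*\Ocal(-mH_V)=\oplus_m\Ocal(-mH)$ is finitely generated. Its proj has the stated properties \cite[Lemma 6.2]{KM}.
\end{proof}

\begin{theorem}\label{thm:fg}
For every $g\ge 2$ and every rational $\mu>19$ the algebra $A_\mu$ is finitely generated.
\end{theorem}
\begin{proof}
As $Y\to X^\bb$ is small, we may compute on $Y$, and $(Y,B+cH)$ is log canonical for $0\le c\le 1$. For small $c>0$ the class $A=(\mu-19)\lambda-cH$ is ample, and $\mu\lambda-H=K_Y+B+cH+A$. Represent $A$ by a general effective $\QQ$-divisor. By \cite[Theorem 1.5]{HaHu}, a log canonical pair whose boundary has an ample summand has a good minimal model or a Mori fibre space. In either case its log canonical algebra is finitely generated.
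\end{proof}

We define
\[
\mu_g:=\inf\{\mu : \mu\lambda-H\text{ is ample on }Y\}.
\]
So $\proj A_\mu=Y$ for $\mu>\mu_g$. The \emph{slope} of a curve $C$ in $Y$ with $\lambda\cdot C>0$ is $H\cdot C/\lambda\cdot C$. It is at most $\mu_g$.

\section{The modification over the boundary components}\label{sec:boundary}

Let $m$ be even and so divisible that the ideal $\Jcal=\Ocal_{X^\bb}(-mH)$ satisfies $\Jcal^k=\Ocal(-kmH)$ for all $k$. Then $Y$ is the blowup of $\Jcal$. We may replace $m$ by any multiple.

\subsection{Isotropic lines}
Let $e\in\Lambda$ be primitive and isotropic, and lift $S=(e^\perp\cap\Lambda)/\ZZ e$ to a sublattice of $\Lambda$. The normalization $(Z,e)=1$ trivializes $\lambda$ and realizes $\DD$ as a tube domain over a quadratic cone $\Ccal\subset S_\RR$. For $\rho\in S_\QQ$ put $\ee^\rho=\exp 2\pi i(\rho,Z)$. The mirrors that meet a small neighborhood of the cusp are those of the roots orthogonal to $e$. Their union is defined by
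\[
\Pi=\prod_{\alpha>0}(1-\ee^\alpha).
\]
Here $\alpha$ runs over the roots of $S$ that are positive on a chosen chamber in $\Ccal$; the product converges on the tube domain \cite[\S 5.1]{L}.

We call $F_\rho=\Pi^m\ee^\rho$ a \emph{term}. Its rate of decay in the direction $v\in\Ccal$ is
\[
o_\rho(v)=(\rho,v)+m\sum_{\alpha>0}\min\{0,(\alpha,v)\},
\]
and we say that the term is \emph{admissible} if $o_\rho\ge0$ on $\Ccal$. In that case $\rho\in\overline\Ccal$. The stabilizer of the cusp permutes the terms up to roots of unity, and it preserves admissibility.

\begin{lemma}\label{lem:adm}
If $\alpha$ is a simple root and $\rho'=\rho+((\rho,\alpha)-m)\alpha$, then $o_\rho\circ s_\alpha=o_{\rho'}$. If $\rho\in\overline\Ccal$ and $(\rho,\alpha)\ge m$ for all simple roots $\alpha$, then $F_\rho$ is admissible.
\end{lemma}
\begin{proof}
Since $s_\alpha$ permutes the positive roots other than $\alpha$, we have
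\[
o_\rho(s_\alpha v)=o_\rho(v)+(\alpha,v)\big((\rho,\alpha)-m\big).
\]
This is the first assertion. Under the hypothesis of the second, $o_\rho$ does not increase when we reflect $v$ in a simple root with $(\alpha,v)<0$. Finitely many such steps bring $v$ into the closed chamber, where $o_\rho(v)=(\rho,v)\ge0$.
\end{proof}

\begin{lemma}\label{lem:terms}
Every section of $\Jcal$ near the cusp is a convergent linear combination of admissible terms. Conversely, along a holomorphic arc in $X-H$ that tends to the cusp, every admissible term has order at least that of $\Jcal$.
\end{lemma}
\begin{proof}
If $s$ is a section, expand $s/\Pi^m$ in a Fourier series. Let $v$ be in the interior of any chamber. Far out in the direction $v$, the product $\Pi$ is a monomial times a function tending to $1$, and $s$ is bounded. So $o_\rho(v)\ge0$ for each exponent $\rho$ that occurs.

For the converse let $O$ be the orbit of an admissible exponent $\rho$. It is a set of lattice points in $\overline\Ccal$. For $k$ a multiple of some $k_0$, the sum $p_k=\sum_{\rho'\in O}F_{\rho'}^k$ converges and is invariant under the stabilizer of the cusp. It extends to $X^\bb$ near the cusp by normality, and so it is a section of $\Jcal^k$. The arc has a direction $v\in\Ccal$, and only finitely many $\rho'\in O$ minimize $(\rho',v)$. The $k$th powers of their leading coefficients cannot add up to zero for all multiples $k$ of $k_0$. So for some such $k$ the order of $p_k$ is at most that of $F_\rho^k$.
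\end{proof}

\subsection{Isotropic planes}
Let $J=\ZZ e+\ZZ f$ be a primitive isotropic plane. Lift $L=(J^\perp\cap\Lambda)/J$ to a sublattice of $\Lambda$, and write $\la\, ,\ra$ for the opposite of its form. It has rank $17$. Let $e',f'$ be the dual basis of a rational isotropic complement of $J$ in $L^\perp$. Modulo $e$, a point of the tube domain is $Z=e'+\tau f'+\omega f+z$ with $z\in L_\CC$.

Let the irreducible components of $R(L)$ have ranks $r_i$, Coxeter numbers $h_i$ and Weyl vectors $\varrho_i$. Put $h=\max h_i$, with $h=0$ if there are no roots. Near the one-dimensional cusp of $J$ the union of the mirrors is defined by
\[
\Theta(\tau,z)=\prod_{a\in R(L),\,a>0}\frac{\vartheta(\tau,\la a,z\ra)}{\eta(\tau)},
\]
where $\vartheta$ is the odd Jacobi theta function. This is a weak Jacobi form of weight $0$ with a character. Its index is the quadratic form $\sum_{a>0}\la a,y\ra^2=\sum_i h_i|y_i|^2$, where $y_i$ is the component of $y$ in the span of the $i$th root system. The form
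\[
q(y)=h|y|^2-\textstyle\sum_i h_i|y_i|^2
\]
is positive semidefinite. Let $u(\tau,z)$ be a linear combination of theta series with rational characteristics of index $mq$; it has weight $\frac12\rk q$. By the theorem of Lefschetz, we can choose $u$ nonzero at any given finite set of points. For an integer $w$ put
\begin{equation}\label{eq:F}
F=\eta^{2mw}\,\Theta^m\,u\,\exp(2\pi i\,mh\omega).
\end{equation}
After shrinking $\G'$, the square of $F$ is automorphic for the stabilizer of $J$ in $\G'$. The weight of $F$ is $mw+\frac12\rk q$. A change of basis of $J$ takes $F$ to a function of the same kind.

\begin{lemma}\label{lem:plane}
Over the one-dimensional cusp of $J$, the pull-back of $\Jcal$ to a toroidal compactification of $X'$ is generated by $\Theta^m\exp(2\pi i\,mh\omega)$.
\end{lemma}
\begin{proof}
Every Fourier--Jacobi coefficient of a local section of $\Jcal$ is divisible by $\Theta^m$. If the coefficient of $\exp(2\pi i h'\omega)$ is nonzero, the quotient is a theta function of index $h'|y|^2-m\sum h_i|y_i|^2$. This index must be semidefinite, so $h'\ge mh$.

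Conversely, take a point of the boundary divisor and let $G$ be the finite group by which the $\G$-stabilizer of its image in the cusp exceeds the $\G'$-stabilizer. Choose $u$ nonzero on the $G$-orbit of the point. The product of the $G$-translates of $F^2$ is a local section of $\Jcal^{2|G|}$, twisted by a power of $\lambda$. Near our point it is a unit times the $2|G|$th power of the proposed generator.
\end{proof}

\begin{corollary}\label{cor:tor}
There is a smooth projective toroidal compactification $\widehat X$ of $X'$, with normal crossing boundary $\partial$, such that $X'\to X$ extends to a morphism $\widehat X\to Y$. The compactification $Y$ is semitoric.
\end{corollary}
\begin{proof}
Begin with a smooth projective toroidal compactification defined by $\G$-invariant fans. Over the one-dimensional cusps the pull-back of $\Jcal$ is invertible by Lemma \ref{lem:plane}. At a point over a zero-dimensional cusp, Lemma \ref{lem:terms} and the valuative criterion show that its integral closure is that of the ideal generated by the admissible terms. The latter is a principal ideal times a monomial ideal. So the normalized blowup of the pull-back of $\Jcal$ is given by a $\G$-invariant subdivision of the fans, and we take a smooth projective invariant refinement of it. Thus $Y$ lies between a toroidal compactification of $X$ and $X^\bb$. Every such normal compactification is semitoric \cite[Theorem 7.18]{AE}.
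\end{proof}

\subsection{Curves in the boundary}

\begin{proposition}\label{prop:bdry}
Let $C\subset Y$ be a curve that maps onto the closure of the cusp of $J$, and put $t=\max\{h+1,6\}$. Then the slope of $C$ is at most $w=12t-\nu(L)$. In particular, if the slope is at least $242$, then $E_8$ is a direct summand of $L$.
\end{proposition}
\begin{proof}
Choose a curve $\widehat C\subset\widehat X$ over $C$; it lies in the boundary divisor $\partial_J$ of $J$. By Lemma \ref{lem:plane}, $F$ defines over the open cusp a section of the pull-back of $(mw+\frac12\rk q)\lambda-mH$. We choose $u$ so that this section is not identically zero on $\widehat C$. We shall show that it has no pole at the remaining points of $\widehat C$. The bound then follows by letting $m$ tend to infinity.

Such a point lies over the cusp of a primitive vector of $J$, which we may take to be $e$. Choose the chamber in $\Ccal$ that has $f$ in its closure and corresponds there to the standard alcove of $R(L)$. To $\rho\in S_\QQ$ we attach the polynomial
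\[
Q_\rho(y)=\big(\rho,\,f'+\tfrac12|y|^2f+y\big),\qquad y\in L_\RR .
\]
For a root $\alpha$ orthogonal to $f$, $Q_\alpha$ is an affine root of $R(L)$. Any other positive root is $\alpha=bf'+af+x$ with $b\ge1$ an integer and $x\in L^\vee$, and $\alpha^2=-2$ gives
\begin{equation}\label{eq:pair}
(\rho,\alpha)=b\,Q_\rho(x/b)-(\rho,f)/b .
\end{equation}

Multiply $F$ by $\prod(1-\ee^\alpha)^m$, the product being taken over the positive roots with $b\ge1$. This does not change the section along $\partial_J$. By the triple product formula the result is a convergent linear combination of terms $F_\rho$ with $(\rho,f)=mh$ and
\[
Q_\rho(y)=mQ_0(y)+\tfrac m2\,q(y-c)+\text{(a nonnegative constant)},
\]
where $c\in L_\QQ$ and
\begin{align*}
Q_0(y)&=t+\tfrac12\sum_{a>0}\la a,y\ra\big(\la a,y\ra-1\big)\\
&=t-\sum_i\frac{r_i(h_i+1)}{24}+\sum_i\frac{h_i}2\Big|y_i-\frac{\varrho_i}{h_i}\Big|^2 .
\end{align*}
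The first expression shows that $Q_0\ge t$ on $L^\vee$. The second shows that $Q_0\ge 7t/24$ everywhere.

We claim that these terms are admissible. Let $\alpha$ be a simple root orthogonal to $f$, belonging to the $i$th component. We have $Q_\rho\circ s_\alpha-Q_\rho=(\rho,\alpha)Q_\alpha$ and $Q_\alpha(\varrho_i/h_i)=1/h_i$. This gives
\[
(\rho,\alpha)=m+m(h-h_i)Q_\alpha(c).
\]
So the substitution $\rho\mapsto\rho'$ of Lemma \ref{lem:adm} replaces $c$ by $s_\alpha c$. We may therefore assume that $c$ lies in the closed alcove, and then $(\rho,\alpha)\ge m$ for these roots. For a simple root with $b=1$, formula \eqref{eq:pair} gives $(\rho,\alpha)\ge m(t-h)\ge m$. For $b\ge2$ it gives
\[
(\rho,\alpha)\ge m\big(\tfrac7{12}t-\tfrac12(t-1)\big)=m(t+6)/12\ge m .
\]
Finally $\rho\in\overline\Ccal$, because $Q_\rho\ge0$. The claim now follows from Lemma \ref{lem:adm}. By Lemma \ref{lem:terms}, each term divided by a local generator of $\Jcal\Ocal_{\widehat X}$ is holomorphic at our point. Hence so is their sum.

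For the last assertion, note that $w\le240$ if $h\le19$. If $h\ge20$ and there is no component $E_8$, then $h$ is the Coxeter number of a component $D_r$, and $w\le 12(2r-1)-r(r-1)\le144$.
\end{proof}

\section{Automorphic forms and lattices with few roots}\label{sec:forms}

Borcherds \cite{Bo} constructed a form $\Phi$ of weight $12$ on $\DD_{\II}$ whose divisor is the reduced sum of the mirrors. Let $T\subset\II$ be primitive of signature $(2,n)$, with orthogonal complement $M$. Following \cite{BKPS} we put
\[
\Phi_M=\Big(\Phi\Big/\prod_{\delta\in R(M)/\pm}\ell_\delta\Big)\Big|_{\DD_T}.
\]
This is automorphic of weight $12+\nu(M)$ for an arithmetic group. Its divisor is the sum of the traces of the mirrors of the roots outside $M$. In particular it vanishes on the mirror of every root of $T$. By changing the embedding of $T$ we may replace $M$ by any lattice in its genus \cite{Ni}. We fix a primitive embedding $\Lambda\subset\II$; the complement $\Lambda^\perp$ has rank $7$.

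\begin{lemma}\label{lem:few}
The genus of an even definite lattice of rank $k$ contains a lattice $M$ with $\nu(M)\le153$ if $k=17$, and one with $\nu(M)\le135$ if $18\le k\le25$. Moreover $\nu_g\le187/\sqrt{2g-2}$.
\end{lemma}
\begin{proof}
By Siegel's theorem \cite{Si}, the average number of roots in a genus of rank $k$ and determinant $d$ is $c_kd^{-1/2}\prod_p\delta_p$. Here $c_k=(2\pi)^{k/2}/\Gamma(k/2)$ and the $\delta_p$ are the local densities. The density of any number in a sum of $j$ hyperbolic planes over $\ZZ_p$ is at most $(1-p^{-j})/(1-p^{1-j})$. So if the lattice splits $j$ hyperbolic planes at every prime, then $\prod_p\delta_p\le\zeta(j-1)/\zeta(j)$.

For $E_8\oplus\la2g-2\ra$ we can take $j=4$, and $c_9\zeta(3)/\zeta(4)<374$. This gives the last assertion.

For the first we may pass to a maximal even overlattice, because every lattice in the genus of the overlattice contains one in the given genus. Then we can take $j=7$, and $\zeta(6)/\zeta(7)<1.01$. We have $c_{17}<434$, $c_{18}<379$, $c_k<321$ for $k\ge19$, and $c_{24}<95$. Since $d\ge2$ unless $k=24$, the average is less than $272$ for $k\ge18$. It is less than $254$ for $k=17$ and $d\ge3$. The even lattices of rank $17$ and determinant $2$ form one genus. That genus contains an overlattice of $A_{17}$ of index $3$, which has $\nu=153$.
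\end{proof}

It follows that $\nu_g\le10$ for $g\ge146$, and that $\nu_g=0$ for $g\ge17500$.

\subsection{The triangle loci}
The lattices in the genus of $E_8\oplus\la2g-2\ra$ are, up to sign, exactly the lattices $N$ that occur in a decomposition $\Lambda=T\oplus N$ with $T\cong\II_{2,10}$. We call the closure in $Y$ of the image of $\DD_T$ a \emph{triangle locus of type $N$}. Its general point represents a $K3$ surface whose Picard lattice is $U\oplus E_8$, the $T_{2,3,7}$ lattice. The triangle locus is birational to $X_T=\mathrm O^+(T)\bs\DD_T$, and
\[
X_T^\bb=\PP(4,10,12,16,18,22,24,28,30,36,42)
\]
is the projectivized space of negative weight deformations of $x^2+y^3+z^7$; see \cite[\S 10]{L} and \cite{HU}.

\begin{lemma}\label{lem:triangle}
A triangle locus of type $N$ contains curves of slope $252-\nu(N)$, so that $\mu_g\ge252-\nu_g$. If $(252-\nu(N))\lambda-H$ is nef on $Y$, then it is trivial on the normalization of the locus, and that normalization is $X_T^\bb$.
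\end{lemma}
\begin{proof}
Every root of $\Lambda$ lies in $T$ or in $N$. The mirrors of $T$ make up the divisor of $\Phi_{E_8^2}$, which has weight $252$. Each mirror of $N$ contains $\DD_T$ and restricts to $-\lambda$ there. So $D=(252-\nu(N))\lambda-H$ is $\QQ$-trivial on $X_T$. The boundary of $X_T^\bb$ has dimension one, so $X_T$ contains complete curves. This proves the first assertion.

The normalization of the locus maps birationally to $X_T^\bb$, and on it $D$ is equivalent to an exceptional divisor. If $D$ is nef, this divisor is antieffective by the negativity lemma, and hence zero. Then $\lambda$ is ample on the normalization, which must therefore be $X_T^\bb$.
\end{proof}

The next lemma recovers a form of Gritsenko \cite{Gr}, which also plays a role in \cite{LO}.

\begin{lemma}\label{lem:D16}
Let $D_{16}\subset\II$ be primitive, with complement $T$. There is a form $\Psi$ of weight $64$ on $\DD_T$ whose divisor is $16$ times the reduced sum of the hyperplanes $\ell_v=0$, where $v$ runs over the projections to $T_\QQ$ of the roots of $\II$ whose projection to $D_{16}\otimes\QQ$ has norm $1$. Each such $v$ is the projection of $32$ roots.
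\end{lemma}
\begin{proof}
The lattices $D_{16}$ and $E_8\oplus D_8$ lie in one genus. In their dual lattices the nonzero vectors of norm less than $2$ all have norm $1$ and lie in the unique class of odd norm. There are $32$ of them in the first case and $16$ in the second. So we can take $\Psi=\Phi_{D_{16}}/\Phi_{E_8\oplus D_8}$, which has weight $252-188$.
\end{proof}

\section{Adjunction along a fibre}\label{sec:adj}

We use adjunction in the form given by Fujino and Hashizume \cite[Theorem 1.2 and Definition 1.3]{FH}. Let $(V,D)$ be a normal pair with $D$ effective, and let $E$ be a log canonical center; the pair need only be log canonical at the generic point of $E$. On the normalization of $E$ we have
\begin{equation}\label{eq:adj}
(K_V+D)|_{E^\nu}=K_{E^\nu}+\sum_P(1-a_P)P+M_E .
\end{equation}
Here $M_E$ is the push-forward of a divisor on a birational model that has nonnegative degree on complete curves. The number $a_P$ is the infimum, over the log canonical places with center $E$, of the log canonical threshold of the pull-back of $P$ over the generic point of $P$. The theorem asserts that $a_P\le1$.

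\begin{lemma}\label{lem:fibre}
Let $(V,D_0)$ be a pair with $D_0$ effective. Let $E\ne V$ be an irreducible component of a fibre of a morphism $\psi$ from $V$ to a projective variety, and assume that the pair is klt at the generic point of $E$. Then $E$ is a log canonical center of $(V,D_0+D_1)$ for some effective $D_1$ that is $\QQ$-trivial on $E$. If $E$ is a complete curve of geometric genus $p$, then $(K_V+D_0)\cdot E\ge2p-2$.
\end{lemma}
\begin{proof}
Pull back a sum of many general hyperplanes through the point $\psi(E)$, and multiply by its log canonical threshold at the generic point of $E$. This threshold is less than $1$, so by Bertini's theorem $E$ is the only center there. The last assertion follows from \eqref{eq:adj}.
\end{proof}

\begin{setting}\label{set}
Let $E$ be an irreducible component, of positive dimension, of a fibre of a morphism from $Y$ to a projective variety. Assume that $E$ meets $X$. Let $\widetilde E$ be an irreducible component of its preimage in $\DD$, and let $T\subset\Lambda$ be the smallest primitive sublattice with $\widetilde E\subset\DD_T$. Denote by $N$ and $M$ the orthogonal complements of $T$ in $\Lambda$ and in $\II$. For rational $v$, the form $\ell_v$ vanishes on $\widetilde E$ if and only if $v\perp T$. The stabilizer of $\widetilde E$ in $\G'$ acts trivially on $N$, because $\G'$ is neat.

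Let $E'$ be the normalization of the closure of the image of $\widetilde E$ in $(X')^\bb$. Let $C\subset E'$ be a general complete intersection of very ample divisors that is a curve; so $C=E'$ if $\dim E=1$. We write $\la D\ra=D\cdot C/\lambda\cdot C$.
\end{setting}

\emph{In the rest of this section we assume that $C$ does not meet the boundary.}

Let $\Lambda_1$ be a primitive lattice with $T\subset\Lambda_1\subset\Lambda$, of signature $(2,n_1)$. Let $P$ be a prime divisor on $E'$ that is not in the boundary. Lift a general point of $P$ to a point $p$ of the normalization of $\widetilde E$, with image $x\in\DD$. Let $R_x$ be the finite root system of the roots of $\Lambda_1$ orthogonal to $x$. All these roots vanish along $P$. We put
\[
\eta_1(P)=\sum_{\delta\in(R_x-N)/\pm}\operatorname{ord}_P\ell_\delta .
\]
The elements of $W(R_x)$ that preserve the germ at $p$ induce on it a cyclic group of automorphisms that fix $P$. We let $\eps_1(P)$ be the order of that group. When $\Lambda_1=\Lambda$ we drop the subscript. Since a mirror that contains $\widetilde E$ restricts to $-\lambda$, we have
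\begin{equation}\label{eq:H}
\la H\ra=\sum_P\eta(P)\la P\ra-\nu(N).
\end{equation}

\begin{lemma}\label{lem:ineq}
If $\dim E<n_1$, then
\[
\sum_P\big(\eta_1(P)-\eps_1(P)+1\big)\la P\ra<n_1+\nu(N\cap\Lambda_1).
\]
\end{lemma}
\begin{proof}
Let $\G_1\subset\G$ be the subgroup that acts trivially on the complement of $\Lambda_1$. Let $X_1$ and $X_1'$ be the quotients of $\DD_{\Lambda_1}$ by $\G_1$ and $\G_1\cap\G'$. As in \eqref{eq:can} we have $K_{X_1}+B_1=n_1\lambda-H_1$, where $H_1$ is defined by the roots of $\Lambda_1$. The map $X_1\to X$ is finite, so the image $E_1$ of $\widetilde E$ in $X_1$ is again a component of a fibre. Choose $D_1$ as in Lemma \ref{lem:fibre} and apply \eqref{eq:adj} to $(X_1,B_1+D_1)$ and $E_1$.

Fix $P$, with image $P_1$ in $E_1^\nu$. Consider the intermediate quotient $X_2=X_1'/W(R_x)$, and let $E_2$ and $P_2$ be the images of $E'$ and $P$. The ramification index of $E'\to E_2^\nu$ at $P$ is $\eps_1(P)$. Let $d$ be that of $E_2^\nu\to E_1^\nu$ at $P_2$. Near $x$ the map $X_1'\to X_2$ is branched exactly along the mirrors. So the crepant pull-back of $B_1+D_1$ to $X_2$ is there the pull-back of $D_1$, which is effective. It follows that $a_{P_2}\le1$.

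Every log canonical place over $E_2$ lies over one over $E_1$, and log canonicity is preserved by crepant generically finite pull-back \cite[Proposition 5.20]{KM}. Hence $d\,a_{P_1}\le a_{P_2}\le1$. Now pull \eqref{eq:adj} back to $E'$. The coefficient of $P$ becomes $1-d\,\eps_1(P)a_{P_1}$, which is at least $1-\eps_1(P)$. As $C$ avoids any given subset of codimension two, we obtain
\[
n_1-\la H_1\ra\ge\la K_{E'}\ra-\sum_P\big(\eps_1(P)-1\big)\la P\ra .
\]
We have $\la K_{E'}\ra>0$, because a submanifold of $\DD$ has negative Ricci curvature and the points where $E'\to X'$ is not an immersion contribute nonnegatively. It remains to insert the analogue of \eqref{eq:H} for $H_1$.
\end{proof}

For an irreducible root system $R$ put
\[
o(A_1)=3,\qquad o(A_2)=4,\qquad o(E_8)=240,
\]
and $o(R)=\rk R+1$ in all other cases.

\begin{lemma}\label{lem:local}
Let $P$ be as above.
\begin{enumerate}
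\item[(i)] If a root in $R_x-N$ is not orthogonal to an irreducible component $R$ of $R(N\cap\Lambda_1)$, then $2\eta_1(P)\ge o(R)\,\eps_1(P)$.
\item[(ii)] Either $2\eta_1(P)\ge3(\eps_1(P)-1)$, or $\eps_1(P)=2$ and $P$ lies on the mirror of a root of $T$. In both cases $\eta_1(P)\ge\eps_1(P)-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\eps=\eps_1(P)$, and let $\gamma\in W(R_x)$ induce a generator of the cyclic group. It preserves the germ at $p$, and therefore preserves $T$ and $N$. We trivialize $\lambda$ near $x$ in a $W(R_x)$-invariant way, so that the $\ell_\delta$ become functions on the germ. Two roots give the same function if and only if they are congruent modulo $N$.

Let $R'$ be an irreducible component of $R_x$ that is not contained in $N$. Then $\gamma$ permutes the functions $\ell_\delta$ with $\delta\in R'-N$. The number of roots in $R'$ that give one function is constant on each orbit; we call it the multiplicity of the orbit. The product of the functions in an orbit is invariant and vanishes on $P$, so it has order at least $\eps$. Hence $R'$ contributes to $2\eta_1(P)$ at least $\eps$ times the sum of the multiplicities.

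(i) Let $R'$ be the component that contains $R$. The $W(R)$-orbit of the given root has at least $\rk R+1$ elements, and at least $240$ if $R=E_8$. All of them give the same function. This settles every case but $R=A_r$ with $r\le2$. There we must exclude that the functions form a single orbit, of multiplicity $r+1$.

Suppose they do. Then every root in $R'-N$ is nonorthogonal to exactly one component of $R(N)$. Choose a basis of $R'$ that contains one of $R'\cap N$. Two simple roots outside $N$ cannot be adjacent, because their sum would be nonorthogonal to two components. So the diagram of $R'$ consists of that of $R$ with some leaves attached. If there were leaves at both ends of $A_r$ (two leaves, when $r=1$), then the highest root of the resulting $A_{r+2}$ would lie outside $N$ and be orthogonal to $R$. So $R'=A_{r+1}$, or $r=2$ and $R'=D_4$. The stabilizer of $R$ in $W(R')$ is $W(R)$ in the first case and $W(R)\times\{\pm1\}$ in the second. So a single orbit accounts for $r+1$ of the $2(r+1)$ roots in $R'-N$, respectively for at most $6$ of the $18$. This is a contradiction.

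(ii) By (i) we may assume that every component of $R_x$ is contained in $N$ or disjoint from it. Let $R'$ be one of the second kind. Its discriminant $\prod_{\delta\in R'}\ell_\delta$ is, up to a constant, the determinant of the matrix of inner products of the differentials of the basic invariants of $W(R')$. The entries are invariants without constant term, so each has order at least $\eps$ along $P$. Hence $R'$ contributes at least $\eps\rk R'$ to $2\eta_1(P)$.

Let $r$ be the total rank of these components. If $r\ge3$ we are done. The components contained in $N$ act trivially on the germ. So if $r=2$, then $\eps\le3$ and $2\eta_1(P)\ge2\eps\ge3(\eps-1)$. If $r\le1$ and $\eps>1$, then $\eps=2$ and the germ is preserved by the reflection in a root $\delta\notin N$. This reflection preserves $T$, and so $\delta\in T$.
\end{proof}

\begin{proposition}\label{prop:small}
If $C$ does not meet the boundary and $\rk T\le11$, then $\la H\ra<242$.
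\end{proposition}
\begin{proof}
By \eqref{eq:H} and Lemma \ref{lem:ineq} for $\Lambda$,
\begin{equation}\label{eq:top}
\la H\ra<19+\sum_P\big(\eps(P)-1\big)\la P\ra .
\end{equation}
Call $P$ \emph{simple} if $2\eta(P)<3(\eps(P)-1)$. By Lemma \ref{lem:local} such a $P$ has $\eps(P)=2$ and lies on a mirror of $T$. Choose $M'$ in the genus of $M$ as in Lemma \ref{lem:few}. The form $\Phi_{M'}$ vanishes on all simple $P$. It does not vanish identically on $\widetilde E$, by the minimality of $T$. So the simple $P$ contribute at most $12+\nu(M')$ to the sum in \eqref{eq:top}.

Let $R_1,\dots,R_s$ be the irreducible components of $R(N)$, with $o(R_1)\le\dots\le o(R_s)$, and let $r$ be their total rank. For $0\le j\le s$ let $\Lambda_j\subset\Lambda$ be the orthogonal complement of $R_{j+1},\dots,R_s$. For a prime divisor $P$, let $j(P)$ be the largest $j$ such that some root of $\Lambda$ outside $N$ that vanishes on $P$ is not orthogonal to $R_j$. Put $j(P)=0$ if there is no such $j$. For $j\ge j(P)$ we have $\eta_j(P)=\eta(P)$ and $\eps_j(P)=\eps(P)$.

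Let $x_j$ be the contribution to \eqref{eq:top} of the nonsimple $P$ with $j(P)=j$. Put $b_0=\frac12$ and $b_j=\frac12o(R_j)-1$ for $j\ge 1$. We apply Lemma \ref{lem:ineq} to $\Lambda_j$. By Lemma \ref{lem:local} all terms on its left hand side are nonnegative, and
\[
\sum_{i\le j}b_ix_i\le 19-r+\sum_{1\le i\le j}\big(\rk R_i+\nu(R_i)\big).
\]
The only case in which Lemma \ref{lem:ineq} does not apply is $j=0$ and $\widetilde E=\DD_{\Lambda_0}$. But then $x_0=0$, so the inequality holds as well. Since $b_0\le b_1\le\dots\le b_s$, summation by parts gives
\[
\sum_jx_j\le2(19-r)+\sum_{j\ge1}\frac{\rk R_j+\nu(R_j)}{b_j}\le38+2r .
\]
For the last step we used that the $j$th quotient is at most $4\rk R_j$. Indeed, it equals $4$ for $A_1$, $5$ for $A_2$ and $128/119$ for $E_8$. For any other system, of rank $n$ and Coxeter number $h$, it is $n(h+2)/(n-1)$, and $h\le4n-6$.

Finally $r\le\rk N=\rk M-7$ and $17\le\rk M\le25$. For $\rk M=17$ we get
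\[
\la H\ra<19+(12+153)+(38+20)=242,
\]
and for $\rk M\ge18$ we get $\la H\ra<19+(12+135)+(38+36)=240$.
\end{proof}

\section{The first flip}\label{sec:flip}

\begin{theorem}\label{thm:main}
Let $g\ge2$.
\begin{enumerate}
\item[(i)] If $\nu_g\le10$, in particular if $g\ge146$, then $\mu_g=252-\nu_g$. The class $\mu_g\lambda-H$ defines a small contraction of $Y$. Its exceptional locus is the union of the triangle loci of a type $N$ with $\nu(N)=\nu_g$, and each of these is contracted to a point. For rational $\mu$ slightly less than $\mu_g$, the variety $\proj A_\mu$ is the flip of this contraction.
\item[(ii)] If $\nu_g>10$, then $252-\nu_g\le\mu_g<242$.
\end{enumerate}
In all cases $a\lambda-\Delta$ is ample on $Y$ for $a>504$.
\end{theorem}
\begin{proof}
We know from Lemma \ref{lem:triangle} that $\mu_g\ge252-\nu_g$. Assume that $\mu:=\mu_g\ge242$. We apply the rationality theorem and the base point free theorem \cite{Fu} to the log canonical pair $(Y,B)$, for which $K_Y+B=19\lambda-H$. They show that $\mu$ is rational and that $\mu\lambda-H$ is semiample, but not ample. Let $\phi$ be the contraction it defines, and let $E$ be an irreducible component of a fibre with $\dim E>0$.

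Since $-H$ is ample over $X^\bb$, the map $E\to X^\bb$ is finite. So $E-X$ has dimension at most one, and every curve in $E$ has slope $\mu$. We shall prove that $E$ is a triangle locus of a type $N^*$ with $\mu=252-\nu(N^*)$.

\smallskip
\emph{Step 1: $E$ meets $X$.} Otherwise $E$ is a curve over the closure of a one-dimensional cusp. By Proposition \ref{prop:bdry} we have $h>0$ for that cusp. So by Lemma \ref{lem:plane} the pull-back of $H$ contains the toroidal boundary divisor, and $(Y,B)$ is klt at the generic point of $E$. Lemma \ref{lem:fibre} gives
\begin{equation}\label{eq:length}
(\mu-19)\,\lambda\cdot E\le2,\qquad\text{whence}\quad\lambda\cdot E\le2/223 .
\end{equation}
But $\lambda$ has degree at least $1/12$ on a modular curve.

\smallskip
\emph{Step 2: $E$ is not a curve that meets the boundary.} Suppose it is. Then \eqref{eq:length} holds again. Choose a curve $\widehat E\subset\widehat X$ over $E$. Let its normalization have genus $p$ and $k$ points on $\partial$. We have $K_{\widehat X}+\partial=19\lambda$ by \cite{Mu}. Lemma \ref{lem:fibre}, applied on $\widehat X$, therefore gives $19\lambda\cdot\widehat E\ge2p-2+k$.

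The stabilizer of $\widehat E$ in $\G/\G'$ makes the normalization of $E\cap X$ a hyperbolic orbifold with at least one puncture. Dividing by the degree of $\widehat E\to E$, we find that its Euler characteristic satisfies
\[
-\chi\le19\lambda\cdot E\le38/223<1/4 .
\]
So it is the orbifold of type $(2,3,\infty)$. An element of $\G/\G'$ that fixes a boundary point acts on the fibre of $\lambda$ there by a twelfth root of unity. In particular, the elements that act trivially on $\widehat E$ act trivially on $\lambda^{12}|_{\widehat E}$. Hence $\lambda^{72}$ descends to a line bundle on the normalization of $E$, and $\lambda\cdot E\ge1/72$. This contradicts \eqref{eq:length}.

\smallskip
From now on we use the notation of \ref{set}. By Step 2, the curve $C$ meets the boundary only over one-dimensional cusps, and only over those whose closure is the image of a curve in $E$. Let $M^*$ be the primitive sublattice of $M$ spanned by $R(M)-N$. These are the roots of $M$ that are not orthogonal to $\Lambda^\perp$.

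\smallskip
\emph{Step 3: $\rk M^*\le16$, and $\Lambda^\perp\subset M^*$ if equality holds.} If $C$ does not meet the boundary, then $\rk T\ge12$ by Proposition \ref{prop:small}. So $\rk M\le16$ and the claim is clear.

Otherwise, let a branch of $C$, lifted to $\widetilde E$, tend to the boundary component of $J$. Its limit in $\PP(T_\CC)$ is a nonreal point of $\PP(J_\CC)$, and so $J\subset T$. Therefore $M$ embeds in the unimodular lattice $\Ncal=(J^\perp\cap\II)/J$ of rank $24$. By Proposition \ref{prop:bdry} the sublattice $L\subset\Ncal$ contains $E_8$. So $\Ncal=E_8\oplus\Ncal'$ with $\Lambda^\perp\subset\Ncal'$. A root that is not orthogonal to $\Lambda^\perp$ lies in $\Ncal'$, and the claim follows.

\smallskip
\emph{Step 4: $R(M^*)$ is of type $D_{16}$ or $E_8^2$.} Let $w-12$ be the number of pairs in $R(M)-N$, and put
\[
s=\Big(\Phi\Big/\prod_{\delta\in(R(M)-N)/\pm}\ell_\delta\Big)\Big|_\DD .
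\]
This is a section of $w\lambda-H$ on $\DD$. Its divisor is the sum of the mirrors of the roots of $\II$ that lie neither in $M$ nor in $\Lambda$. So it is not identically zero on $\widetilde E$. It is invariant under the stabilizer of $\widetilde E$ in $\G'$, and so it defines a section on $C$.

This section has no pole at the boundary points of $C$. Indeed, $\Phi_{\Lambda^\perp}$ vanishes on $H$, and so a power of it is a holomorphic section of the corresponding line bundle on $Y$, hence on $\widehat X$. We obtain $s$ from $\Phi_{\Lambda^\perp}$ by dividing by forms $\ell_\delta$ with $\delta\perp J$. These are affine linear functions of $(\tau,z)$ that cut out components of its remaining zero divisor on the toroidal chart.

We conclude that
\begin{equation}\label{eq:w}
\mu=w-\la\operatorname{div}s\ra\le w .
\end{equation}
So $R(M^*)$ has rank at most $16$ and at least $460$ roots. The number of roots of an irreducible system is its rank times its Coxeter number. This leaves only $D_{16}$ and $E_8^2$, each with $480$ roots. Thus $w=252-\nu(M^*\cap N)$ and $\nu(M^*\cap N)\le10$.

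\smallskip
\emph{Step 5: $M^*$ is unimodular.} If not, then $M^*=D_{16}$, and we have the form $\Psi$ of Lemma \ref{lem:D16}. Consider the $32$ roots that project to one of the vectors $v$ of that lemma. At least three of them lie outside $\Lambda$, for otherwise their differences would put a $D_{14}$ in $M^*\cap N$. None of them lies in $M$: otherwise all would, and those outside $\Lambda$ would lie in $M^*$. So $\Psi$ is not identically zero on $\widetilde E$, and $s$ vanishes to order at least $3$ on each hyperplane $\ell_v=0$.

Moreover, $\Psi$ is nonzero at the boundary points of $C$. For if $v\perp J$, the image in $\Ncal$ of a root over $v$ would have a component of norm $1$ in $\Ncal'\otimes\QQ$, which is impossible. So the divisor of $\Psi$ does not come near the cusp of $J$. As that cusp has codimension at least two, $\Psi$ does not vanish on it.

It follows that $\la\operatorname{div}s\ra\ge3\cdot64/16=12$. Then \eqref{eq:w} gives $\mu\le240$, a contradiction.

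\smallskip
\emph{Step 6: conclusion.} We now have $\II=M^*\oplus T^*$ with $T^*\cong\II_{2,10}$ and $\Lambda^\perp\subset M^*$. So $\Lambda=T^*\oplus N^*$ with $N^*=M^*\cap N$, and $E$ lies in a triangle locus of type $N^*$. By \eqref{eq:w} we have
\[
\mu\le252-\nu(N^*)\le252-\nu_g\le\mu .
\]
Hence equality holds throughout, and $\nu_g\le10$. This proves (ii), and also the formula for $\mu_g$ in (i). By Lemma \ref{lem:triangle}, $\phi$ contracts every triangle locus of a type with $\nu_g$ pairs of roots to a point. So $E$ is such a locus, and the exceptional locus is as stated. It has dimension $10$, so $\phi$ is small.

The class $-(K_Y+B)$ is $\phi$-ample, and the flip exists by \cite{Bi}. For $\mu'$ slightly less than $\mu$, the class $\mu'\lambda-H$ is the sum of the pull-back of an ample class and a small positive multiple of $K_Y+B$. So it is ample on the flip.
\end{proof}

\section{Application to $K3$ surfaces of small genus}\label{sec:git}

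Let $g\in\{3,4,5\}$. Write $\II=U^2\oplus E_8^3$ and $\Lambda=U^2\oplus E_8^2\oplus\ZZ v$, with $v$ primitive in the last summand $E_8$. Then $\Lambda^\perp$ is $D_7$, $E_6\oplus A_1$ or $A_7$. So $\Phi_{\Lambda^\perp}$ has weight $k=54$, $49$ or $40$. We write its divisor as $H+D$.

The components of $D$ come from the nonzero vectors of norm less than $2$ in the dual of $\Lambda^\perp$. Up to sign, such a vector is the projection of some $y\in E_8$ with $0\le r=\la y,v\ra\le g-1$. Its norm is $|y|^2-r^2/(2g-2)$, so $y$ is a root and $r>0$. The values of $r$ that occur are $1,2$ for $g=3$ and $1,2,3$ for $g=4,5$. The corresponding divisor parametrizes the surfaces with an isotropic class of degree $r$.

By \cite{SD} and \cite{LT}, the complement of $D$ in $X$ is therefore the moduli space of the following surfaces, with rational double points allowed: quartics for $g=3$, cubic sections of a smooth quadric in $\PP^4$ for $g=4$, and complete intersections of three quadrics in $\PP^5$ for $g=5$. In each case these surfaces fill the natural parameter space (a projective space or a Grassmannian) up to codimension two. Let $\mathfrak M_g$ be the GIT quotient of that parameter space.

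\begin{corollary}
For $g=3,4,5$ and every rational $s\ge0$, the section algebra of $\lambda+sD$ is finitely generated. Its proj is $X^\bb$ for $s=0$, the semitoric compactification $Y$ for small $s>0$, and $\mathfrak M_g$ for large $s$.
\end{corollary}
\begin{proof}
For $s>0$ the class $\lambda+sD$ is proportional to $(k+s^{-1})\lambda-H$, and $k>19$. So Theorem \ref{thm:fg} and Corollary \ref{cor:tor} apply. Residues identify $\lambda$ with $\Ocal(1)$ on the parameter space, as in the proof of \cite[Theorem 8.6]{L}. By \cite[Theorem 7.6]{L}, the algebra of automorphic forms with arbitrary poles along $D$ has, up to truncation, the algebra of invariants as its model. Since the latter is finitely generated, it agrees with the section algebra of $\lambda+sD$ for $s$ large.
\end{proof}

For $g=3$ much more is proved in \cite{ADL}. The walls in degree $6$ have been studied by Greer, Laza, Li, Si and Tian; we do not determine them here.

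\begin{problem}
Is $\mu_g=252-\nu_g$ for every $g$? For quartics $\nu_3=72$, and the value $180$ agrees with the first wall found in \cite{LO} and \cite{ADL}. One would also like a modular description of the flipped locus. We expect it to parametrize polarized surfaces with a singularity of type $E_{12}$, as it does for quartics.
\end{problem}

\begin{thebibliography}{99}

\bibitem{Al} V.~Alexeev, \emph{Log canonical singularities and complete moduli of stable pairs}, arXiv:alg-geom/9608013.

\bibitem{AE} V.~Alexeev, P.~Engel, \emph{Compact moduli of K3 surfaces}, Ann. of Math. 198 (2023); arXiv:2101.12186.

\bibitem{ADL} K.~Ascher, K.~DeVleming, Y.~Liu, \emph{K-stability and birational models of moduli of quartic K3 surfaces}, Invent. Math. 232 (2023).

\bibitem{Bi} C.~Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012), 325--368.

\bibitem{Bo} R.~Borcherds, \emph{Automorphic forms on $O_{s+2,2}(\RR)$ and infinite products}, Invent. Math. 120 (1995).

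\bibitem{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev, N.~Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7 (1998).

\bibitem{CH} M.~Cornalba, J.~Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem{Fu} O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem{FH} O.~Fujino, K.~Hashizume, \emph{Adjunction and inversion of adjunction}, Nagoya Math. J. 249 (2023); arXiv:2105.14531.

\bibitem{Gr} V.~Gritsenko, \emph{Reflective modular forms and applications}, Russian Math. Surveys 73 (2018).

\bibitem{HU} K.~Hashimoto, K.~Ueda, \emph{The ring of modular forms for the even unimodular lattice of signature $(2,10)$}, Proc. Amer. Math. Soc. 150 (2022).

\bibitem{HaHu} K.~Hashizume, Z.-Y.~Hu, \emph{On minimal model theory for log abundant lc pairs}, J. Reine Angew. Math. 767 (2020); arXiv:1906.00769.

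\bibitem{HH} B.~Hassett, D.~Hyeon, \emph{Log canonical models for the moduli space of curves: the first divisorial contraction}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{Hu} K.~Hulek, \emph{Nef divisors on moduli spaces of abelian varieties}, in: Complex analysis and algebraic geometry, de Gruyter, 2000.

\bibitem{Ka} Y.~Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. 105 (1991).

\bibitem{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{LO} R.~Laza, K.~O'Grady, \emph{Birational geometry of the moduli space of quartic K3 surfaces}, Compos. Math. 155 (2019); arXiv:1607.01324.

\bibitem{LT} Z.~Li, Z.~Tian, \emph{Moduli space of quasi-polarized K3 surfaces of degree 6 and 8}, arXiv:1304.3219.

\bibitem{L} E.~Looijenga, \emph{Compactifications defined by arrangements II: locally symmetric varieties of type IV}, Duke Math. J. 119 (2003); arXiv:math/0201218.

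\bibitem{Mu} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem{Ni} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).

\bibitem{SD} B.~Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J. Math. 96 (1974).

\bibitem{Si} C.~L.~Siegel, \emph{\"Uber die analytische Theorie der quadratischen Formen}, Ann. of Math. 36 (1935).

\end{thebibliography}

\end{document}
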